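\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\begin{document}
\title[Dynamical Localization in Two-Valued Quasicrystals]{Dynamical Localization in Two-Valued Quasicrystals: Substitution Potentials with Pure Point Spectrum at Arbitrarily Weak Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently small $\lambda>0$ we construct a one-dimensional potential that takes only the values $0$ and $\lambda$, is generated by a primitive substitution, and is dynamically localized. Every operator in the hull has pure point spectrum, and the eigenfunctions obey uniform stretched exponential bounds from above and below. Thus singular continuous spectrum and anomalous transport, as seen in the Fibonacci Hamiltonian, are not general features of two-valued quasicrystals, even at weak coupling. The Lyapunov exponent vanishes on the spectrum, and the proof works with its values at complex energies.
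\end{abstract}

\maketitle

\section{Introduction}

We consider the time evolution generated in $\ell^2(\Z)$ by
\begin{equation}\label{oper}
[H_\omega\psi](n)=\psi(n+1)+\psi(n-1)+\lambda\omega_n\psi(n),
\end{equation}
where $\lambda>0$ and $\omega\in\{0,1\}^\Z$ describes a quasicrystal made of two kinds of atoms. Spreading is measured by the outside probabilities and the moments,
$$
P(N,t)=\sum_{|n|\ge N}|\langle e^{-itH_\omega}\delta_0,\delta_n\rangle|^2,\qquad
\langle|X|^p\rangle(t)=\sum_{n}|n|^p|\langle e^{-itH_\omega}\delta_0,\delta_n\rangle|^2 .
$$
The transport exponents $\beta^\pm(p)$ are the upper and lower limits of $\log\langle|X|^p\rangle(t)/(p\log t)$ as $t\to\infty$.

The basic example is the Fibonacci Hamiltonian,
$$
\omega_n=\chi_{[1-\tau,1)}(n\tau+\theta \bmod 1),\qquad \tau=\tfrac{\sqrt5-1}{2}.
$$
Its spectrum is purely singular continuous, and its time-averaged transport exponents are positive at every coupling \cite{DKL}. Damanik and Tcheremchantsev \cite{DT} used transfer matrices at complex energies to bound $\beta^+(p)$ from above and to find the large coupling asymptotics of the fastest time-averaged spreading rate. Damanik, Gorodetski and Yessen \cite{DGY} identified this rate for all $\lambda$. Such behavior, intermediate between ballistic motion and the localization of the Bernoulli--Anderson model \cite{CKM}, is the standard picture of a one-dimensional quasicrystal.

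The usual setting in which to ask how general this picture is consists of substitution potentials. A substitution $S$ maps the letters of a finite alphabet $\mathcal A$ to words. It is primitive if, for some $k$, every word $S^k(a)$ contains every letter. Its subshift $\Omega_S$ consists of the sequences all of whose subwords occur in some $S^k(a)$, and potentials are obtained by applying a map $f:\mathcal A\to\R$ letter by letter. In the aperiodic case, there is no absolutely continuous spectrum \cite{K}, and the spectrum is a set of measure zero on which the Lyapunov exponent vanishes \cite{L}. What is left is the question of eigenvalues. They have been excluded for many families by means of repetitions or palindromes; see \cite{BG,HKS} and the surveys \cite{D1,D2}. On the other hand, localization has been suggested numerically for the Rudin--Shapiro potential \cite{DJR}. We show that two values and a weak coupling suffice for complete localization.

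\begin{theorem}\label{t.main}
There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0)$, there are a primitive substitution $S$ and a map $f:\mathcal A\to\{0,1\}$ with the following property. For every $x\in\Omega_S$, the operator \eqref{oper} with $\omega_n=f(x_n)$ has pure point spectrum, and
$$
\sup_{t\in\R}|\langle e^{-itH_\omega}\delta_m,\delta_n\rangle|\le C'\exp\big(-|m-n|^{1/2}\big),
$$
where $C'$ does not depend on $x,m,n$. The same $S$ and $f$ work for all couplings in a neighborhood of $\lambda$.
\end{theorem}

Let us describe the potentials. For an integer $M\ge1$, put
$$
D_M=\Big\{\frac{k+l\tau}{M}\bmod 1: k,l\in\Z,\ -M\le l<M\Big\},\qquad J=2M^2-1 .
$$
List the points of $D_M$ as $0=d_0<\dots<d_J$ and let $d_{J+1}=1$. Let $a(x)$ be the $1$-periodic function that equals $a$ on the \emph{step} $[d_a,d_{a+1})$. Given a finite binary word $B$, define
$$
c_a=1^{2a}0^{2(J-a)},\qquad W_a=c_aB\qquad(0\le a\le J).
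$$
We call $c_a$ a \emph{cluster} and $W_a$ a \emph{block}. All blocks have length $\ell=2J+|B|$. Let $v_\theta\in\{0,1\}^\Z$ be the sequence whose $j$-th block, on the sites $j\ell+1,\dots,(j+1)\ell$, is $W_{a(\theta+j\tau)}$. The subshift $\Omega(M,B)$ consists of the sequences each of whose subwords occurs in some $v_\theta$.

These sequences are of cut-and-project type: $v_\theta(n)$ is the indicator function of a finite union of arcs in $\R/\Z\times\Z/\ell\Z$, evaluated at $(\theta+n\tau/\ell,n)$. For $M=1$, the sequence $a(\theta+j\tau)$ is the Fibonacci sequence, so that $v_\theta$ is quasi-Sturmian and the spectrum is purely singular continuous \cite{DL}. We will take $M$ large.

The transfer matrix of a binary word $w=w_1\dots w_m$ is
$$
\Phi_w(E)=\begin{pmatrix}E-\lambda w_m&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-\lambda w_1&-1\\1&0\end{pmatrix}.
$$
We call $B$ \emph{admissible} if, for every $E\in[-3,3]$ and every subword $w$ of $B$,
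\begin{equation}\label{adm}
\|\Phi_B(E)\|>(\ell/\lambda)^{20},\qquad \|\Phi_w(E)\|<\|\Phi_B(E)\|^4 .
\end{equation}

\begin{theorem}\label{t.loc}
There are absolute constants $M_0,C_0$ such that the following holds. Let $M\ge M_0$ and $0<\lambda<5^{-5J}$, and suppose that $B$ is admissible. Then $H_\omega$ has pure point spectrum for every $\omega\in\Omega(M,B)$. Every eigenfunction, normalized by $|\psi(m_0)|=\|\psi\|_\infty=1$, obeys
\begin{equation}\label{twosided}
\frac1{C'}\,e^{-|m-m_0|^{\gamma_+}}\le|\psi(m)|+|\psi(m+1)|\le C'e^{-|m-m_0|^{\gamma_-}},
\end{equation}
where
$$
\frac12<\gamma_-=1-\frac{C_0}{M^2},\qquad\gamma_+=1-\frac1{C_0M^2},
$$
and $C'$ depends only on $M,B,\lambda$.
\end{theorem}

\begin{coro}\label{c.dyn}
Under the assumptions of Theorem~\ref{t.loc}, uniformly in $\omega$,
\begin{equation}\label{dynloc}
\sup_{t\in\R}|\langle e^{-itH_\omega}\delta_m,\delta_n\rangle|\le C'\exp\big(-\tfrac12|m-n|^{\gamma_-}\big).
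\end{equation}
In particular, $\sup_tP(N,t)$ decays faster than any power of $N$, all moments are bounded in time, and $\beta^\pm(p)=0$ for every $p>0$. The spectrum has box-counting dimension zero.
\end{coro}

Theorem~\ref{t.main} follows from these statements, with $\lambda_0=5^{-5J}$ for $M=M_0$, and the next result. Note that \eqref{adm} is an open condition on $\lambda$.

\begin{theorem}\label{t.exist}
{\rm(a)} For every $M$ and every $\lambda\in(0,1)$, there is an admissible word.

{\rm(b)} For all $M$ and $B$, there are a primitive substitution $S$ and a map $f:\mathcal A\to\{0,1\}$ such that $\Omega(M,B)=f(\Omega_S)$.
\end{theorem}

We are not aware of an earlier two-valued substitution potential with pure point spectrum. The constructions of point spectrum in \cite{AD,DG} use perturbations that are not restricted to finitely many values. Closest in method is the work of Jitomirskaya and Kachkovskiy \cite{JK} on quasi-periodic potentials that are Lipschitz monotone in the phase; see \cite{JLS} for an extension that allows flat pieces. From \cite{JK} we take the approximate phase independence of eigenvalue counting functions along continued fraction denominators, and the count of resonant phases that feeds into the localization scheme of \cite{J}. Lifting eigenvalues by unique continuation is familiar from random operators; compare \cite{BK}.

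Two obstacles have to be overcome. First, a two-valued potential seems to offer no useful monotonicity, because the switches $0\to1$ and $1\to0$ are equally frequent as the phase moves. In our model, the upward switches of a block happen at $J$ different phases, whereas the downward switches all happen at once. They occur in a cluster so weak that together they move at most one eigenvalue across any given energy. The word $B$ acts as a barrier at every energy, which makes these weak switches effective.

Second, the monotone theory relies on a positive Lyapunov exponent, and here there is none. We replace it by a Legendre transform $h(n)$ of the Lyapunov exponent at complex energies. This function bounds the logarithm of the transfer matrix norm across $n$ blocks. A Wegner estimate then gives an inequality of the form $h(2n)\ge2h(n)-Ch(2n/M^2)$, which propagates almost linear growth from one scale to the next.

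Let us also say what is not proved. Our sequences depend on $\lambda$, and the smallness of $\lambda$ is essential to the argument. The constant $M_0$ is effective but very large. As in the Rudin--Shapiro case, the alphabet $\mathcal A$ has more than two letters even though the potential has two values. We do not know whether a substitution on two letters can be localized, or whether one two-valued substitution potential can be localized at every coupling.

\section{Eigenvalue Counting for Weak Clusters}\label{s.2}

Our aim in this section is to compare finite-volume determinants with the Lyapunov exponent and to prove a Wegner estimate. In Sections~\ref{s.2} and~\ref{s.3}, $M$ exceeds an absolute constant and $0<\lambda<5^{-5J}$. All spectra lie in $(-3,3)$, and $E\in[-3,3]$. Constants $C,c$ are absolute, while $C',c'$ may depend on $M,B,\lambda$. None of them depends on $E$ or $\theta$.

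A \emph{box} is a finite interval of sites. Restrictions to boxes carry Dirichlet boundary conditions and thus have simple eigenvalues. We write $\nu(A,E)$ for the number of eigenvalues of $A$ that are at most $E$. Cutting one bond or deleting an end site changes this number by at most one.

\subsection{The Rotation and the Clusters}

Let $F_0=F_1=1$ and $F_{k+1}=F_k+F_{k-1}$. For $k\ge1$ and $j\ne0$,
\begin{equation}\label{dio}
\Big|\tau-\frac{F_{k-1}}{F_k}\Big|<\frac1{F_k^2},\qquad\frac32\le\frac{F_{k+1}}{F_k}\le2,\qquad\dist(j\tau,\Z)\ge\frac1{3|j|}.
\end{equation}
It follows that any $n$ consecutive multiples of $\tau$ meet, modulo $1$, every open interval of length $6/n$.

\begin{lemma}\label{l.rot}
Let $n\ge40$ and $\delta_n=12/(M^2n)$. For every $\theta$, any $n$ consecutive integers include a $j$ such that $(\theta+j\tau,\theta+j\tau+\delta_n]$ contains no integer and $a(\theta+j\tau+\delta_n)>a(\theta+j\tau)$.
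\end{lemma}

\begin{proof}
We may assume that the integers are $0,\dots,n-1$. Each open half of $(\theta,\theta+\delta_n)$ contains a point $(k+l\tau)/M$ with $-Mn<l\le0$. Since $\delta_n<1/(3n)$, by \eqref{dio} these two points cannot both lie in $\Z+\tau\Z$. Let $y$ be one that does not. For a suitable $0\le j<n$, the number $d=y+j\tau$ has the form $(k+l\tau)/M$ with $-M<l\le0$. Thus $d\in D_M+\Z$ and $d\notin\Z$. By \eqref{dio}, $\dist(d,\Z)\ge1/(3M^2)>\delta_n$, and the claim follows.
\end{proof}

\begin{lemma}\label{l.cluster}
{\rm(a)} If $a\ne a'$ and $e\in\R^2$ is a unit vector, then $|\det(\Phi_{c_a}e,\Phi_{c_{a'}}e)|\ge\lambda^2$.

{\rm(b)} If $A,A'$ are restrictions to the same box whose potentials take values in $[0,\lambda]$ and differ only within $2J$ consecutive sites of the box, then $|\nu(A,E)-\nu(A',E)|\le1$.
\end{lemma}

\begin{proof}
Let $\psi,\psi'$ be real solutions at energy $E$ for two potentials $V,V'$ on $[1,2J]$ with values in $[0,\lambda]$. Suppose they have the same unit initial vector $(\psi(1),\psi(0))$. One-step transfer matrices and their inverses have norm at most $5$. Hence the vectors $(\psi(j+1),\psi(j))$ and $(\psi'(j+1),\psi'(j))$ have length at least $5^{-2J}$ and differ by at most $2J\lambda5^{2J}\le\frac125^{-2J}$. Therefore
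\begin{equation}\label{pairs}
\psi(j)\psi'(j)+\psi(j+1)\psi'(j+1)\ge\tfrac125^{-4J}\ge\lambda\qquad(1\le j<2J).
\end{equation}
The Wronskian of $\psi$ and $\psi'$ at the right end equals $\sum_j(V'(j)-V(j))\psi(j)\psi'(j)$. Two clusters differ, with a constant sign, on a union of adjacent pairs of sites. This gives (a).

For (b), let $A_t$ have the constant potential $t$ on the $2J$ sites. By monotonicity, it suffices to compare $A_0$ and $A_\lambda$. If their counts differed by two or more, two different eigenvalue branches would cross $E$. By simplicity, they would do so at different times $t\ne t'$. The corresponding eigenvectors $\psi,\psi'$ satisfy $(t-t')\sum\psi(j)\psi'(j)=0$, where the sum is over the $2J$ sites. They can be normalized to enter these sites with the same unit vector, which contradicts \eqref{pairs}.
\end{proof}

\subsection{Determinants at Complex Energies}

Let $H_{\theta,n}$ be the restriction of $H_{v_\theta}$ to the blocks $0,\dots,n-1$. The limit $\cN(E)=\lim_n\nu(H_{\theta,n},E)/n$ exists, is independent of $\theta$, and equals $\ell$ times the integrated density of states. We also write $\cN$ for the associated measure, which has mass $\ell$.

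\begin{lemma}\label{l.disc}
If $q$ is a Fibonacci number, then $|\nu(H_{\theta,q},E)-q\cN(E)|\le11$ for all $\theta$ and $E$.
\end{lemma}

\begin{proof}
Let $q=F_k$ and $p=F_{k-1}$. For $r\in\Z$, let $\nu^{(r)}$ be the counting function at $E$ of the word formed by the blocks $W_{a((r+jp)/q)}$, $0\le j<q$. Since $p$ and $q$ are coprime, these words are cyclic permutations of one another. Cutting one bond in each, we find $|\nu^{(r)}-\nu^{(0)}|\le2$. With $r=\lfloor q\theta\rfloor$, we have
$$
\frac{r+jp-1}q<\theta+j\tau<\frac{r+jp+2}q\qquad(0\le j<q).
$$
The function $a$ is nondecreasing on the closure of this interval, except for at most three values of $j$. As $W_a$ is sitewise nondecreasing in $a$, Lemma~\ref{l.cluster}(b) gives
$$
\nu^{(r+2)}-3\le\nu(H_{\theta,q},E)\le\nu^{(r-1)}+3 .
$$
Thus $|\nu(H_{\theta,q},E)-\nu^{(0)}|\le5$ for every $\theta$. Cutting a long box into pieces of $q$ blocks yields $|q\cN(E)-\nu^{(0)}|\le6$.
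\end{proof}

Fix $E$ and define, for $s\ge1$,
$$
L(s)=\int\log|E+ie^{-s}-t|\,d\cN(t).
$$
By the Thouless formula \cite{CL}, this is $\ell$ times the Lyapunov exponent at $E+ie^{-s}$, so $L(s)\ge0$. Moreover,
\begin{equation}\label{Lprime}
-L'(s)=\int\frac{e^{-2s}}{(E-t)^2+e^{-2s}}\,d\cN(t).
\end{equation}
The central quantity of this paper is
$$
h(x)=\min_{s\ge1}\big(xL(s)+80s\big),\qquad x>0 .
$$
Clearly, $h(x)$ is nondecreasing and $h(x)/x$ is nonincreasing.

\begin{lemma}\label{l.det}
Let $q$ be a Fibonacci number. For all $\theta$ and $s\ge1$,
\begin{equation}\label{detlow}
\log|\det(E+ie^{-s}-H_{\theta,q})|\ge qL(s)-78s .
\end{equation}
If $w$ consists of $q$ consecutive blocks of $v_\theta$, then
\begin{equation}\label{normup}
\log\|\Phi_w(E)\|\le h(q).
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be $H_{\theta,q}$, possibly with its first or last site or both deleted, and let $m$ be its size. By Lemma~\ref{l.disc}, $|\nu(A,\cdot)-\frac m\ell\cN|\le13$. For $z=E+ie^{-s}$, the variation of $t\mapsto\log|z-t|$ on $[-3,3]$ is at most $2s+\log37\le6s$. Integration by parts gives
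$$
\Big|\log|\det(z-A)|-\frac m\ell L(s)\Big|\le78s ,
$$
which includes \eqref{detlow}. Up to sign, the entries of $\Phi_w(E)$ are four such determinants evaluated at $E$. Since $|\det(E-A)|\le|\det(z-A)|$, we obtain $\log\|\Phi_w(E)\|\le qL(s)+78s+\log2$ for every $s\ge1$.
\end{proof}

Let $u(n)$ be the maximum of $\log\|\Phi_w(E)\|$ over all words $w$ that lie within $n$ consecutive blocks of some $v_\theta$. Every positive integer is a sum of distinct, nonconsecutive Fibonacci numbers, and the terms smaller than $n$ in such a sum add up to less than $2n$. Allowing for two incomplete blocks, \eqref{normup} shows the following. If $w$ lies within $n'$ consecutive blocks and $n\ge1$, then
\begin{equation}\label{split}
\log\|\Phi_w(E)\|\le4u(n)+\sum_ih(q_i)
\end{equation}
for some distinct Fibonacci numbers $q_i\ge n$ with $\sum_iq_i\le n'$.

\subsection{A Wegner Estimate}

For $n\ge40$, put
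$$
\e_n=\frac{\lambda e^{-3u(n)}}{64n^2\ell^2},\qquad I_n=(E-\e_n,E+\e_n].
$$

\begin{prop}\label{p.weg}
{\rm(a)} Let $m\ge n$, and let $\theta_1,\dots,\theta_r$ have mutual distances at least $\delta_n$ in $\R/\Z$. Then at most $m$ of the operators $H_{\theta_i,m}$ have an eigenvalue in $I_n$.

{\rm(b)} $\cN(I_n)\le\delta_n$.
\end{prop}

\begin{proof}
Write $\e=\e_n$ and consider
$$
\Psi(\theta)=\sum_{j=0}^{m-1}\lfloor\theta+j\tau\rfloor-\nu(H_{\theta,m},E+\e),\qquad\theta\in\R .
$$
Let $0<\delta<1$. Call the block $j$ exceptional if $(\theta+j\tau,\theta+j\tau+\delta]$ contains an integer. On the other blocks, $v_{\theta+\delta}\ge v_\theta$. Let $\chi$ be the indicator function of the sites in those other blocks where the inequality is strict. Applying Lemma~\ref{l.cluster}(b) once to each exceptional block, we get
\begin{equation}\label{incr}
\Psi(\theta+\delta)-\Psi(\theta)\ge\nu(H_{\theta,m},E+\e)-\nu(H_{\theta,m}+\lambda\chi,E+\e)\ge0 .
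\end{equation}
So $\Psi$ is nondecreasing, and $\Psi(\theta+1)=\Psi(\theta)+m$.

Now let $\delta=\delta_n$. By Lemma~\ref{l.rot}, any $n$ consecutive blocks of the box contain two adjacent sites where $\chi=1$. Put $U=e^{u(n)}$ and $t_0=\lambda/(4n\ell U)$, so that $\e\le t_0\le\lambda$. Suppose that $0\le t\le t_0$ and that $\psi$ is a unit eigenvector of $H_{\theta,m}+t\chi$ with eigenvalue in $I_n$. The one-step transfer matrices for $\psi$ differ by at most $2t_0$ from those of $v_\theta$ at energy $E$. Expanding the products, we see that the transfer matrices for $\psi$ within $n$ consecutive blocks have norm at most
$$
U(1+2t_0U)^{n\ell}\le2U .
$$
The mass of $\psi$ on $n$ consecutive blocks is therefore at most $4n\ell U^2$ times its mass on an adjacent pair in them where $\chi=1$. Cover the box by such groups of blocks, using each block at most twice. This gives $\langle\psi,\chi\psi\rangle\ge(8n\ell U^2)^{-1}$.

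Consequently, every eigenvalue of $H_{\theta,m}+t\chi$ increases with at least this speed while it lies in $I_n$. Since $t_0/(8n\ell U^2)=2\e$, an eigenvalue that exceeds $E-\e$ at $t=0$ exceeds $E+\e$ at $t=t_0$. Hence
$$
\nu(H_{\theta,m}+\lambda\chi,E+\e)\le\nu(H_{\theta,m},E-\e),
$$
and \eqref{incr} yields
$$
\#\big(\sigma(H_{\theta,m})\cap I_n\big)\le\Psi(\theta+\delta_n)-\Psi(\theta).
$$
Summing over the $\theta_i$ proves (a). The integral of the right-hand side over $[0,1]$ is $m\delta_n$. Dividing by $m$ and letting $m\to\infty$ proves (b).
\end{proof}

The Wegner estimate forces $h$ to be almost linear. Define
$$
s_n=\log\frac{M^2n\ell}{\e_n}=3u(n)+\log\frac{64M^2n^3\ell^3}\lambda .
$$

\begin{lemma}\label{l.lin}
If $n\ge40$ and $0<y\le x\le M^2n$, then
\begin{equation}\label{lin}
h(y)\le\frac yx\,h(x)+80s_n .
\end{equation}
\end{lemma}

\begin{proof}
For $s\ge s_n$, \eqref{Lprime} and Proposition~\ref{p.weg}(b) give
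$$
-L'(s)\le\delta_n+\ell\,(e^{-s}/\e_n)^2\le\frac{13}{M^2n}.
$$
Thus $xL(s)+80s$ is increasing for $s\ge s_n$, and its minimum is attained at some $s\le s_n$. For this $s$, we have $h(y)\le yL(s)+80s\le\frac yxh(x)+80s_n$.
\end{proof}

\section{Stretched Exponential Growth and Localization}\label{s.3}

We now assume that $B$ is admissible, and we prove Theorem~\ref{t.loc} and Corollary~\ref{c.dyn}.

\subsection{The Initial Scale}

Put $g=\log\|\Phi_B(E)\|$. Transfer matrices within a cluster have norm at most $5^{2J}\le1/\lambda$, and $64M^2\le1/\lambda$. Hence \eqref{adm} implies $g\ge1$, $u(1)\le5g$ and $\log(64M^2\ell^3/\lambda)\le g$. It follows that
\begin{equation}\label{crude}
u(n)\le5ng,\qquad s_n\le20ng .
\end{equation}

\begin{lemma}\label{l.init}
We have $h(x)\ge gx/2$ for $0<x\le M/2$.
\end{lemma}

\begin{proof}
Write the singular value decomposition as $\Phi_B=e^g\,\xi\eta^T+e^{-g}\,\xi'\eta'^T$, with orthonormal bases $\xi,\xi'$ and $\eta,\eta'$. Let $\rho_a=\langle\eta,\Phi_{c_a}\xi\rangle$. For $a\ne a'$, Lemma~\ref{l.cluster}(a) gives $\lambda^2\le(|\rho_a|+|\rho_{a'}|)/\lambda$. So $|\rho_a|\ge\lambda^3/2$ for all $a$ with at most one exception.

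Let $a$ be nonexceptional and $|b|\le e^{-g}$, and recall that $e^{-g}\le\lambda^{20}$. The $\eta$-component of $\Phi_{c_a}(\xi+b\xi')$ has modulus at least $\lambda^4$, and the $\eta'$-component has modulus at most $2/\lambda$. Therefore
$$
\Phi_B\Phi_{c_a}(\xi+b\xi')=\mu(\xi+b'\xi'),\qquad|\mu|\ge\lambda^4e^g\ge e^{g/2},\quad|b'|\le2\lambda^{-5}e^{-2g}\le e^{-g}.
$$
The transfer matrix across $q$ nonexceptional blocks thus has norm at least $e^{gq/2}$.

Let $q\in[M/2,M)$ be a Fibonacci number. Every step has length at most $1/M$, so for some $\theta$ the points $\theta+j\tau$, $0\le j<q$, avoid the exceptional step. By \eqref{normup}, $h(q)\ge gq/2$. Since $h(x)/x$ is nonincreasing, the lemma follows.
\end{proof}

\subsection{Propagation to All Scales}

Let $n_0=10^6$.

\begin{prop}\label{p.growth}
For $x\ge y\ge n_0$ and integers $n\ge n_0$,
\begin{align}
h(y)&\le2(y/x)^{1/2}h(x),\label{g1}\\
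s_n&\le Ch(n),\label{g2}\\
h(x)&\ge c'x^{1-CM^{-2}}.\label{g3}
\end{align}
\end{prop}

\begin{proof}
We first show by induction on the scale that
\begin{equation}\label{doub}
h(2x)\ge\sqrt2\,h(x)
\end{equation}
for all $x\ge n_0$. If $n_0\le x\le M/2$, we use \eqref{lin} with $n=40$, then \eqref{crude} and Lemma~\ref{l.init}:
$$
h(2x)\ge2h(x)-128000\,g\ge\Big(2-\frac{256000}x\Big)h(x)\ge\sqrt2\,h(x).
$$

Suppose that \eqref{doub} holds on $[n_0,X]$, where $X\ge M/2$. By iteration and monotonicity, \eqref{g1} holds for $n_0\le y\le x\le2X$. Let $n_0\le n\le2X$. By \eqref{crude} and Lemma~\ref{l.init}, $4u(n_0)\le40h(n_0)$. Hence \eqref{split} and \eqref{g1} give
$$
u(n)\le40h(n_0)+\sum_{n_0\le F_k\le n}2(F_k/n)^{1/2}h(n)\le Ch(n).
$$
Also, $h(n)\ge g$, and $h(n)\ge\frac12(n/n_0)^{1/2}h(n_0)\ge n^{1/2}$. Since $s_n\le3u(n)+g+3\log n$, we obtain \eqref{g2} for $n_0\le n\le2X$, with a constant that does not depend on $X$ or $M$.

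Now take $x\in(X,2X]$ and $n=\lceil x/\sqrt M\rceil$. For large $M$ we have $n_0\le n\le2x/\sqrt M$ and $2x\le M^2n$. Thus
$$
h(2x)\ge2h(x)-160s_n\ge2h(x)-Ch(n)\ge(2-CM^{-1/4})h(x).
$$
For $M$ larger than an absolute constant, this extends \eqref{doub} to $[n_0,2X]$. Hence \eqref{doub}, \eqref{g1} and \eqref{g2} hold at all scales.

To improve the exponent, suppose that $h(2x)\ge2^\gamma h(x)$ for $x\ge x_1$, where $x_1\ge n_0$ and $\frac12\le\gamma\le1$. For $x\ge M^2x_1$, take $n=\lceil2x/M^2\rceil$. Then $h(n)\le2(n/x)^\gamma h(x)\le6M^{-2\gamma}h(x)$. By \eqref{lin} and \eqref{g2},
$$
h(2x)\ge(2-CM^{-2\gamma})h(x).
$$
So $\gamma$ may be replaced by $1-CM^{-2\gamma}$, at the cost of replacing $x_1$ by $M^2x_1$. Starting from $\gamma=\frac12$, one such step gives $1-C/M$. A second gives $1-CM^{-2}$, because $M^{2C/M}$ is bounded. This proves \eqref{g3}.
\end{proof}

\subsection{Absence of Double Resonances}

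The next estimate holds for all phases and all energies.

\begin{prop}\label{p.two}
There is $R$, depending only on $M$ and $\ell$, with the following property. If $\omega\in\Omega(M,B)$, $\psi$ solves the difference equation $H_\omega\psi=E\psi$, and $r=|m-m'|\ge R$, then
\begin{equation}\label{two}
\min\{|\psi(m)|,|\psi(m')|\}\le2\exp\Big(-\frac1{10}h\Big(\frac r{4\ell}\Big)\Big)\max_{|i-m|\le3r}|\psi(i)| .
\end{equation}
\end{prop}

\begin{proof}
Only finitely many sites are involved, so we may assume that $\omega=v_\theta$. Let $m$ and $m'$ lie in the blocks $j$ and $j'$. Choose a Fibonacci number $q$ with $q\le|j-j'|<2q$, so that $q\ge r/(4\ell)$. Put $n=\lceil q/M\rceil$. For large $R$, we have $n\ge n_0$, and Proposition~\ref{p.growth} gives
\begin{equation}\label{small}
s_n\le CM^{-1/2}h(q).
\end{equation}

Consider the boxes formed by the blocks $b,\dots,b+q-1$, where $j-b$ or $j'-b$ belongs to $[q/5,4q/5-1]$. There are more than $q$ such values of $b$, and any two differ by less than $3q$. By \eqref{dio}, the phases $\theta+b\tau$ have mutual distances at least $1/(9q)\ge\delta_n$. By Proposition~\ref{p.weg}(a), one of these boxes has no eigenvalue in $I_n$. Call it $[m_1,m_2]$, and let $i\in\{m,m'\}$ be the site for which it was chosen.

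Write $Q_\Lambda(z)$ for the characteristic polynomial of the restriction to a box $\Lambda$. Cramer's rule gives
\begin{equation}\label{poisson}
|\psi(i)|\le\frac{|Q_{[i+1,m_2]}(E)|\,|\psi(m_1-1)|+|Q_{[m_1,i-1]}(E)|\,|\psi(m_2+1)|}{|Q_{[m_1,m_2]}(E)|}.
\end{equation}
Each determinant in the numerator is an entry of $\Phi_w(E)$ for a word $w$ lying within at most $4q/5$ blocks. We apply \eqref{split}, in which at most $C\log M$ numbers $q_i$ occur, and bound each $h(q_i)$ by \eqref{lin} with $x=q$. The logarithm of the modulus of either determinant is then at most
$$
\tfrac45h(q)+Cs_n\log M .
$$

All $q\ell$ zeros of $Q=Q_{[m_1,m_2]}$ have distance at least $\e_n$ from $E$, and $e^{-s_n}\le\e_n/(q\ell)$. Hence $|Q(E+ie^{-s_n})|\le2|Q(E)|$. By \eqref{detlow},
$$
\log|Q(E)|\ge qL(s_n)-78s_n-\log2\ge h(q)-160s_n .
$$
In view of \eqref{small}, for large $M$ both quotients of determinants in \eqref{poisson} are at most $e^{-h(q)/10}$. Since $m_1-1$ and $m_2+1$ are within distance $3r$ of $m$, this proves \eqref{two}.
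\end{proof}

\subsection{Bounds for Eigenfunctions and Dynamics}

\begin{proof}[Proof of Theorem~\ref{t.loc}.]
By Schnol's theorem \cite{CL}, spectrally almost every $E$ admits a nonzero polynomially bounded solution $\psi$. Fix $m$ with $\psi(m)\ne0$. By \eqref{g3}, the right-hand side of \eqref{two} decays faster than any power of $r$. So $\psi(m')$ does too, and $E$ is an eigenvalue. Thus the spectrum is pure point.

Let $\psi$ be an eigenfunction with $|\psi(m_0)|=\|\psi\|_\infty=1$. Then \eqref{two} gives
\begin{equation}\label{decay}
|\psi(m)|\le2\exp\Big(-\frac1{10}h\Big(\frac{|m-m_0|}{4\ell}\Big)\Big)\qquad(|m-m_0|\ge R).
\end{equation}
Together with \eqref{g3}, this is the upper bound in \eqref{twosided}. The constant factor in the exponent is absorbed by increasing $C_0$.

For the lower bound, we show that $h$ is sublinear at the eigenvalue $E$. Let $n$ be large. Near $m_0$, identify $\omega$ with a translate of some $v_\theta$, with $m_0$ in block $0$. Let $\tilde\psi$ equal $\psi$ on the blocks $-n,\dots,n$ and vanish elsewhere. By \eqref{decay} and $h(n/4)\ge h(n)/4$,
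$$
\|(H-E)\tilde\psi\|\le4e^{-h(n)/40}\le e^{-h(n)/50}\|\tilde\psi\|
$$
for every operator $H$ that has the same potential on these blocks.

The letters $a(\theta'+j\tau)$, $|j|\le n$, are constant for $\theta'$ in an interval that contains $\theta$ and has endpoints of the form $(k+l\tau)/M$ with $|l|\le M(n+1)$. By \eqref{dio}, it contains a subinterval of length $1/(7M^2n)$. An orbit of the rotation visits this subinterval with frequency $1/(7M^2n)$, and distinct visits are more than $2n+3$ steps apart. The corresponding translates of $\tilde\psi$ have disjoint supports, and so do their images under $H-E$. Consequently,
$$
\cN\big([E-e^{-h(n)/50},E+e^{-h(n)/50}]\big)\ge\frac1{7M^2n}.
$$
By \eqref{Lprime}, $-L'(s)\ge1/(14M^2n)$ for $1\le s\le h(n)/50$.

Given a large $x$, take $n=\lfloor x/(1120M^2)\rfloor$. Then $xL(s)+80s$ is nonincreasing on $[1,h(n)/50]$, so its minimum is attained at some $s\ge h(n)/50$. For this $s$,
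$$
h(2x)\le2h(x)-80s\le2h(x)-h(n)\le\Big(2-\frac nx\Big)h(x)\le(2-cM^{-2})h(x).
$$
The threshold for $x$ does not depend on $E$, and $h(x)\le xL(1)+80$ is bounded uniformly in $E$ for fixed $x$. Thus $h(x)\le C'x^{1-cM^{-2}}$ for $x\ge1$. By \eqref{g2}, $u(n)$ obeys a bound of the same form. A transfer matrix and its inverse have equal norms, so the lower bound in \eqref{twosided} follows after increasing $C_0$ once more. Finally, we choose $M_0$ so large that $\gamma_->\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dyn}.]
We follow the standard argument for uniformly localized eigenfunctions \cite{DJLS}. Let $\psi_j$ be an orthonormal eigenbasis, with $|\psi_j|$ maximal at $m_j$, and write $\gamma=\gamma_-$. By \eqref{twosided},
$$
\sum_j|\psi_j(m)\psi_j(n)|\le C'\sum_{i\in\Z}e^{-|m-i|^\gamma-|n-i|^\gamma}\sum_{j:\,m_j=i}|\psi_j(i)|^2 .
$$
The inner sum is at most $1$, and $|m-i|^\gamma+|n-i|^\gamma\ge\frac12|m-n|^\gamma+\frac12|m-i|^\gamma$. This proves \eqref{dynloc}, and with it the statements about $P(N,t)$ and the moments.

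By \eqref{twosided}, every eigenvalue lies within $C'e^{-n^{1/2}}$ of an eigenvalue of the restriction to some subword of length $2n+1$. There are at most $C'n$ such subwords. Hence $C'n^2$ intervals of length $C'e^{-n^{1/2}}$ cover the spectrum, which therefore has box-counting dimension zero.
\end{proof}

\section{Construction of the Potentials}\label{s.4}

This section contains the proof of Theorem~\ref{t.exist}.

\subsection{Admissible Words}

For a nonempty binary word $X$, let
$$
\sigma(X)=\{E\in\R:|\tr\Phi_X(E)|\le2\}
$$
be the spectrum of the periodic operator with period $X$. It is a union of at most $|X|$ intervals in $[-2,2+\lambda]$. We build $B$ from long repetitions of two periodic words, a device that also appears in Avila's construction of thin spectra \cite{A}. Constants in this subsection may depend on $\lambda$.

We use the following known result on the Bernoulli--Anderson model; see \cite[Sections~2 and~3]{BDF}. Let $w$ be uniformly distributed in $\{0,1\}^n$. There is a continuous, strictly positive function $\Gamma$ on $[-2,2+\lambda]$ such that, for every $\eta>0$,
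\begin{equation}\label{ldt}
\mathbb P\Big(\Big|\frac1n\log\|\Phi_w(E)\|-\Gamma(E)\Big|\ge\eta\Big)\le C'e^{-c'n},
\end{equation}
with constants that depend on $\eta$ but not on $n$ or $E\in[-2,2+\lambda]$.

\begin{lemma}\label{l.disj}
There are binary words $X,Y$ with $\sigma(X)\cap\sigma(Y)=\emptyset$.
\end{lemma}

\begin{proof}
We first show that a random word $w$ of length $2n$ satisfies
\begin{equation}\label{trace}
\mathbb P\big(|\tr\Phi_w(E)|\le3\big)\le C'e^{-c'n}
\end{equation}
uniformly in $E\in[-2,2+\lambda]$. Let $A_1,A_2$ be the transfer matrices of the two halves of $w$. Put $\eta=\frac1{10}\min\Gamma$ and write $\Gamma=\Gamma(E)$. By \eqref{ldt}, outside an event of exponentially small probability,
$$
e^{(\Gamma-\eta)n}\le\|A_i\|\le e^{(\Gamma+\eta)n},\qquad\|A_1A_2\|,\ \|A_2A_1\|\ge e^{2(\Gamma-\eta)n}.
$$
Write $A_i=\|A_i\|\xi_i\zeta_i^T+O(\|A_i\|^{-1})$ with unit vectors $\xi_i,\zeta_i$. Then
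$$
A_1A_2=\|A_1\|\|A_2\|\langle\zeta_1,\xi_2\rangle\,\xi_1\zeta_2^T+O(e^{2\eta n}),
$$
and similarly for $A_2A_1$. For large $n$, both $|\langle\zeta_1,\xi_2\rangle|$ and $|\langle\zeta_2,\xi_1\rangle|$ are therefore at least $\frac12e^{-4\eta n}$. Taking the trace gives
$$
|\tr A_1A_2|\ge\tfrac14e^{(2\Gamma-10\eta)n}-O(e^{2\eta n})>3,
$$
which proves \eqref{trace}.

By \eqref{trace} and Fubini's theorem, some word $X$ of length $2n$ has $|\sigma(X)|\le C'e^{-c'n}$. Choose one point in each of the at most $2n$ components of $\sigma(X)$. Let $m=\lceil\sqrt n\rceil$. For large $n$, \eqref{trace} provides a word $Y$ of length $2m$ with $|\tr\Phi_Y|>3$ at all these points. The derivative of $\tr\Phi_Y$ on $[-3,3]$ is at most $e^{Cm}$ in modulus. Hence $|\tr\Phi_Y|>2$ on all of $\sigma(X)$ if $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exist}(a).]
Take $X,Y$ from Lemma~\ref{l.disj}. The polynomial
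$$
\det(\Phi_X\Phi_Y-\Phi_Y\Phi_X)
$$
does not vanish identically. Indeed, at a zero of $\tr\Phi_X$, the matrix $\Phi_Y$ is hyperbolic and $\Phi_X$ has no real eigenvector. In an eigenbasis of $\Phi_Y$, both off-diagonal entries of $\Phi_X$ are then nonzero, and the commutator is invertible. It follows that $\Phi_X(E)$ and $\Phi_Y(E)$ have a common eigenvector for only finitely many $E$.

Let $p(E)$ and $p'(E)$ be the logarithms of the spectral radii of $\Phi_X(E)$ and $\Phi_Y(E)^r$, where $r\ge1$ is an integer. These functions are continuous and nonnegative, and $p+p'$ has a positive minimum on $[-3,3]$. We fix $r$ so large that the compact set
$$
Z=\{E\in[-3,3]:p\le2p'\text{ and }p'\le2p\}
$$
contains none of the finitely many energies above. This is possible because, at each of them, either $p'=0<p$, or $p'\to\infty$ as $r\to\infty$.

Let $B=X^NY^{rN}$ and let $N\to\infty$. All error terms below are uniform in $E\in[-3,3]$. The Cayley--Hamilton theorem gives $e^{kp}\le\|\Phi_X^k\|\le C'ke^{kp}$ for $k\ge1$, and likewise for $\Phi_Y^r$. Every subword $w$ of $B$ therefore obeys
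$$
\log\|\Phi_w\|\le N(p+p')+O(\log N).
$$
Outside $Z$, we compare the two factors of $\Phi_B=\Phi_Y^{rN}\Phi_X^N$ and get
$$
\log\|\Phi_B\|\ge N|p-p'|-O(\log N)\ge\tfrac13N(p+p')-O(\log N).
$$
On $Z$, both matrices are uniformly hyperbolic, and the expanding direction of $\Phi_X$ stays away from the contracting direction of $\Phi_Y$. There, $\log\|\Phi_B\|=N(p+p')+O(1)$. Since $\ell=O(N)$, both conditions in \eqref{adm} hold for large $N$.
\end{proof}

\subsection{The Substitution}

We use the classical self-similarity of the golden mean rotation; see \cite{Q} for background on substitutions.

\begin{proof}[Proof of Theorem~\ref{t.exist}(b).]
Recall that $\tau^2=1-\tau$, so $\tau^2\in D_M$. Put
$$
G_0(x)=\tau^2x,\qquad G_1(x)=\tau^2x+\tau,\qquad G_2(x)=\tau^2x+\tau^3,
$$
where $G_0,G_1$ are defined on $[0,1)$ and $G_2$ on $[\tau^2,1)$. Their ranges are $[0,\tau^2)$, $[\tau,1)$ and $[\tau^2,\tau)$. Under the rotation by $\tau$, the point $\tau^2x$ passes through $G_0(x),G_1(x)$ if $x<\tau^2$, and through $G_0(x),G_1(x),G_2(x)$ otherwise. In both cases it then arrives at $\tau^2x'$, where $x'=x+\tau\bmod1$.

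We claim that $G_i(x)\in D_M$ implies $x\in D_M$. Let $y=G_i(x)\in D_M$, and write $y\in M^{-1}\Z+b'\tau$ with $b'\in M^{-1}\Z\cap[-1,1)$. Using $\tau^{-2}=2+\tau$, we find that $x\in M^{-1}\Z+b\tau$, where $b\in M^{-1}\Z$ is given by
$$
b=y+\tau^2b'\quad(i=0),\qquad b=y+\tau^2b'-1\quad(i=1,2).
$$
In the first case, $y\in[0,\tau^2)$ and $b\in[-\tau^2,2\tau^2)$. In the second, $y\in[\tau^2,1)$ and $b\in[-1,\tau^2)$. Thus $-1\le b<1$, as claimed.

It follows that $a(G_i(x))$ is constant on each step in the domain of $G_i$. We can therefore define a substitution $S_0$ on $\{0,\dots,J\}$ by letting $S_0(a(x))$ be the word of two or three letters $a(G_i(x))$. It maps the itinerary $(a(x+j\tau))_{j\ge0}$ of $x$ to the itinerary of $\tau^2x$. Hence $S_0^k(a)$ is a subword of an itinerary and has length at least $2^k$. Every word that occurs in some itinerary corresponds to a set of phases with nonempty interior, so it occurs in all itineraries with bounded gaps. Consequently, $S_0$ is primitive, and its language is that of the itineraries.

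Finally, let $\mathcal A=\{0,\dots,J\}\times\{1,\dots,\ell\}$ and $\iota(a)=(a,1)\cdots(a,\ell)$. Cut $\iota(S_0(a))$ into $\ell$ consecutive words of equal length, and let $S((a,i))$ be the $i$-th of them. Then $S\circ\iota=\iota\circ S_0$. So $S^k((a,i))$ is a subword of $\iota(S_0^k(a))$ of length at least $2^k$. As before, $S$ is primitive, and its language consists of the subwords of the images of itineraries under $\iota$. If $f((a,i))$ is the $i$-th symbol of $W_a$, then $f(\Omega_S)=\Omega(M,B)$.
\end{proof}

\end{document}
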